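\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\Bv}{\boldsymbol{v}}
\newcommand{\Bf}{\boldsymbol{f}}
\newcommand{\Bg}{\boldsymbol{g}}
\newcommand{\Bo}{\boldsymbol{\omega}}
\newcommand{\BU}{\boldsymbol{U}}
\newcommand{\BV}{\boldsymbol{V}}
\newcommand{\BW}{\boldsymbol{W}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mO}{\mathcal{O}}
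\newcommand{\mS}{\mathcal{S}}

\begin{document}

\title[Steady Compressible Flows below the Critical Exponent]
{Regularity of Steady Compressible Navier-Stokes Flows below the Critical
Adiabatic Exponent and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For large data, three-dimensional steady flows of a viscous gas with pressure
$\rho^\gamma$ are known to exist with locally bounded density when $\gamma>3$.
Below $3$ the energy estimate is supercritical. We prove that $3$ is
nevertheless not the threshold for regularity. There is $\gamma_0<3$, depending
only on the ratio of the viscosities, such that for $\gamma_0<\gamma\leq3$ every
suitable weak solution has locally bounded density and velocity, whatever the
size of the data. For every $\gamma\in(2,3)$, the dimension of the singular set
is strictly smaller than the value $(3-\gamma)/(\gamma+1)$ suggested by scaling.
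The proof localizes the energy on level sets of an approximate Bernoulli
function, across which the energy flux is quadratic rather than cubic. As
applications, we solve the no-slip problem with locally bounded density and
remove point singularities with scaling-invariant bounds.
\end{abstract}

\maketitle

\section{Introduction and main results}

Steady flows of a viscous isentropic gas in a domain $\Omega\subset\R^3$ are
governed by
\begin{equation}\label{CNS}
\left\{
\begin{aligned}
&\div(\rho\Bu)=0,\\
&\div(\rho\Bu\otimes\Bu)-\mu\Delta\Bu-(\mu+\lambda)\nabla\div\Bu+\nabla P
=\rho\Bf+\Bg .
\end{aligned}
\right.
\end{equation}
Here $\rho\geq0$ is the density, $\Bu$ is the velocity, and $P=\rho^\gamma$ with
$\gamma>1$ is the pressure. The viscosities satisfy $\mu>0$ and
$2\mu+3\lambda\geq0$, and the forces $\Bf,\Bg$ belong to $L^\infty(\Omega)$. Set
\[
a=\frac{\gamma-1}{\gamma+1},\qquad \sigma=1-2a=\frac{3-\gamma}{\gamma+1}.
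\]
The system is invariant under the scaling
\begin{equation}\label{scaling}
(\rho,\Bu,\Bf,\Bg)(y)\longmapsto
\big(r^{1-a}\rho,\ r^{a}\Bu,\ r^{1+2a}\Bf,\ r^{2+a}\Bg\big)(x+ry),
\end{equation}
which multiplies the pressure by $r^{1+a}$. The Dirichlet integral of the
rescaled velocity over the unit ball equals
\begin{equation}\label{scaledenergy}
r^{-\sigma}\int_{B_r(x)}|\nabla\Bu|^2\,dy .
\end{equation}
Thus the energy is subcritical for $\gamma>3$, critical for $\gamma=3$, and
supercritical for $\gamma<3$.

The existence theory for large data goes back to Lions \cite{Lions}, who treated
$\gamma>5/3$. After the improvements in \cite{NN,BN,FSW}, among others, weak
solutions were obtained for all $\gamma>1$ by Jiang and Zhou \cite{JZ} in the
periodic case and by Plotnikov and Weigant \cite{PW} under the no-slip
condition. Much less is known about regularity. Lions \cite[Chapter 6]{Lions}
obtained solutions with locally bounded density for $\gamma>1$ in two dimensions
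and for $\gamma>3$ in three dimensions. In the same two ranges, Mucha and
Pokorn\'y \cite{MP,PM} constructed solutions whose density is bounded up to a
slip boundary. For $5/3<\gamma<3$, the standard estimates give only
$P\in L^{3(\gamma-1)/\gamma}$, which is weaker than square integrability (cf.
\cite[Chapter 4]{NS}).

This leaves the question of whether the restriction $\gamma>3$ is a real
threshold, that is, whether large steady flows can develop unbounded density as
soon as the energy becomes supercritical. We know of no earlier boundedness
result for large data with a fixed $\gamma<3$. The purpose of this paper is to
show that $3$ is not the threshold.

We work with solutions that satisfy the local energy inequality, as is customary
for incompressible flows \cite{CKN,Struwe88}. The enthalpy and the Bernoulli
function are
\[
h(P)=\frac{\gamma}{\gamma-1}P^{1-1/\gamma},\qquad H=\frac{|\Bu|^2}{2}+h(P).
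\]

\begin{definition}
Let $\gamma>2$. A pair $(\rho,\Bu)$ with $\rho\geq0$,
$P\in L^{3/2}_{loc}(\Omega)$ and $\Bu\in W^{1,2}_{loc}(\Omega)$ is a \emph{weak
solution} if \eqref{CNS} holds in the sense of distributions. It is
\emph{suitable} if
\begin{equation}\label{LEI}
\begin{aligned}
&\int\big(\mu|\nabla\Bu|^2+(\mu+\lambda)(\div\Bu)^2\big)\varphi\,dx\\
&\quad\leq\int\Big(\rho H\Bu-\mu\nabla\frac{|\Bu|^2}{2}
-(\mu+\lambda)\Bu\div\Bu\Big)\cdot\nabla\varphi\,dx
+\int(\rho\Bf+\Bg)\cdot\Bu\,\varphi\,dx
\end{aligned}
\end{equation}
for all $0\leq\varphi\in C_0^\infty(\Omega)$. A point is \emph{regular} if
$\rho$ and $\Bu$ are essentially bounded near it. The other points of $\Omega$
form the \emph{singular set} $\mS$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
There are numbers $\gamma_0=\gamma_0(\lambda/\mu)\in(2,3)$ and, for each
$\gamma_1\in(2,3)$, $\alpha=\alpha(\gamma_1,\lambda/\mu)\in(0,1)$, such that the
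following statements hold for every suitable weak solution of \eqref{CNS}.
\begin{enumerate}
\item[(i)] If $\gamma_0<\gamma\leq3$, then $\mS=\emptyset$. More precisely,
\begin{equation}\label{regular}
\rho\in L^\infty_{loc}(\Omega),\qquad
\Bu\in W^{1,q}_{loc}(\Omega)\quad\text{for all }q<\infty .
\end{equation}
\item[(ii)] If $\gamma_1\leq\gamma\leq3$, then either $\mS=\emptyset$ or its
Hausdorff dimension satisfies
\[
\dim_{\mathcal H}\mS\leq\frac{3-\gamma}{\gamma+1}-\alpha .
\]
\end{enumerate}
\end{theorem}

Two comments on the scope of the theorem are in order.

\begin{remark}
The essential point is that $\gamma_0$ and $\alpha$ are independent of the
forces, the mass, the domain and the solution. Part (i) therefore concerns a
fixed supercritical system with arbitrarily large data. Vacuum is allowed, and
there is no symmetry assumption and no restriction on the Mach or Reynolds
number.
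\end{remark}

\begin{remark}
We do not compute $\gamma_0$, and the value produced by the proof is presumably
close to $3$. Whether the density is bounded for all $\gamma>1$, in particular
for $\gamma=5/3$ and $\gamma=7/5$, is not decided here. Neither is its
boundedness up to a no-slip wall.
\end{remark}

The solutions produced by the usual approximation scheme are suitable. Hence
Theorem \ref{main} extends the existence of regular flows past the exponent $3$.

\begin{theorem}\label{thm:exist}
Let $\gamma_0<\gamma\leq3$, let $\Omega\subset\R^3$ be a smooth bounded domain,
and let $\Bf,\Bg\in L^\infty(\Omega)$ and $M>0$. Then \eqref{CNS} has a suitable
weak solution with $\Bu\in W^{1,2}_0(\Omega)$ and $\int_\Omega\rho\,dx=M$ which
satisfies \eqref{regular}.
\end{theorem}

For $\gamma<3$, a point singularity with the homogeneity of \eqref{scaling} has
finite energy, so it is the simplest candidate for a counterexample to
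regularity. Our second application excludes it, whatever its amplitude.

\begin{theorem}\label{thm:remove}
Let $\gamma_0<\gamma<3$, and let $(\rho,\Bu)$ be a weak solution of \eqref{CNS}
in $B_1\setminus\{0\}$ such that, for some constant $A$,
\begin{equation}\label{typeI}
|\Bu(x)|\leq A|x|^{-a},\qquad\rho(x)\leq A|x|^{a-1}.
\end{equation}
Then $(\rho,\Bu)$ is a weak solution in $B_1$ and the origin is a regular point.
\end{theorem}

The main difficulty in the proof of Theorem \ref{main} is the convective flux
$\rho H\Bu$ in \eqref{LEI}. It is cubic, so that cutting off on balls produces
constants which grow with the solution. It would disappear if $\varphi$ were a
function of $H$, because $\div(\rho\Bu)=0$. For incompressible flows, level sets
of the head pressure and multipliers built from it give estimates without
smallness; see \cite{FR,Struwe95,KPR,BGLWX}. Those arguments rely on an elliptic
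equation for the head pressure. No such equation is available here, and $H$ is
not even known to be weakly differentiable.

We therefore replace $h(P)$ by a function $\tilde h$ such that both
$\nabla\tilde h$ and $\rho(h(P)-\tilde h)$ are controlled in $L^2$ by the
dissipation, uniformly down to vacuum. It is obtained by averaging the pressure
over a length comparable with $1/\rho$. With the resulting test function, the
energy of the region where the flow has structure finer than $r$ is bounded by a
universal multiple of the energy of the region where its structure has size
comparable with $r$. Widman's hole-filling argument \cite{Widman} then gives a
decay $r^\alpha$ with a universal $\alpha$, which beats the factor $r^{-\sigma}$
in \eqref{scaledenergy} when $\sigma<\alpha$. We also use the effective viscous
flux and the renormalized continuity equation as in \cite{Lions}, a compactness
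proof of $\eps$-regularity as in \cite{Lin}, and a regularity scale in the
spirit of \cite{CN}.

Section \ref{sec:pre} contains local estimates for the pressure and an
$\eps$-regularity lemma. Theorem \ref{main} is proved in Section \ref{sec:main},
and Theorems \ref{thm:exist} and \ref{thm:remove} in Section \ref{sec:appl}. The
function $\tilde h$ is constructed in Appendix \ref{app}.

\section{Preliminaries}\label{sec:pre}

From now on $2<\gamma_1\leq\gamma\leq3$, so that $1/3<a\leq1/2$ and
$\rho\leq1+P^{1/2}$. A dilation of $x$ reduces the system to the case $\mu=1$
without changing $\lambda/\mu$. The constants $C,c>0$ depend only on $\gamma_1$
and $\lambda/\mu$, and $C_K,c_K$ depend on $K$ as well. Constants denoted by $A$
may depend on the solution, but never on the scale $r$. In this section and the
next, $(\rho,\Bu)$ is a suitable weak solution.

Let $(v)_{x,r}$ be the mean of $v$ over $B_r(x)$. Fix
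$0\leq\kappa\in C_0^\infty(B_{1/8})$ with $\int\kappa=1$, and put
\begin{gather*}
\bar\Bu=\kappa*\Bu,\qquad\bar P=\kappa*P,\qquad
F=\|\Bf\|_{L^\infty}+\|\Bg\|_{L^\infty},\\
\nu=2+\lambda,\qquad\Bo=\curl\Bu,\qquad G=P-\nu\div\Bu .
\end{gather*}
Since $\rho\Bu\in L^2_{loc}$ is divergence free, the momentum equation reads
\begin{equation}\label{Geq}
\nabla G+\curl\Bo=\rho\Bf+\Bg-\div(\rho\Bu\otimes\Bu)
=\rho\Bf+\Bg-\rho\Bu\cdot\nabla\Bu .
\end{equation}
For the same reason, a constant vector $\boldsymbol c$ can be subtracted from
the transported velocity. Testing with the Bogovskii operator
\cite[Section III.3]{Galdi} then shows that, for a ball $B=B_r(x)\Subset\Omega$
and $P\in L^q(B)$ with $1<q<\infty$,
\begin{equation}\label{Necas}
\|P-(P)_{x,r}\|_{L^q(B)}\leq C(q,r)\,
\big\||\nabla\Bu|+\rho|\Bu||\Bu-\boldsymbol c|+F(1+\rho)\big\|_{L^q(B)} .
\end{equation}

\begin{lemma}\label{lem:pressure}
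Let $1\leq t\leq6$, $B_t\Subset\Omega$, $F\leq1$, and
$\|\nabla\Bu\|_{L^2(B_t)}\leq K$, $|\bar\Bu(0)|\leq K$. Then
\begin{equation}\label{Posc}
\|P-\bar P(0)\|_{L^{3/2}(B_t)}\leq
C_K\big(1+\bar P(0)\big)\big(\|\nabla\Bu\|_{L^2(B_t)}+F\big).
\end{equation}
If in addition $t=5$ and $\bar P(0)\leq1$, then
\begin{equation}\label{revH}
\int_{B_4}|\nabla\Bu|^2dx\leq C_K\big(\|\nabla\Bu\|_{L^{3/2}(B_5)}+F\big).
\end{equation}
\end{lemma}

\begin{proof}
All norms are taken over $B_t$. Let $\Bv=\Bu-\bar\Bu(0)$. By the
Sobolev-Poincar\'e inequality,
\[
\|\Bv\|_{6}\leq C\|\nabla\Bu\|_{2},\qquad
\|\Bv\|_{3}\leq C\|\nabla\Bu\|_{3/2},\qquad\|\Bu\|_6\leq CK .
\]
The mean in \eqref{Necas} may be replaced by $\bar P(0)$. Hence
$X=\|P-\bar P(0)\|_{3/2}$ satisfies
\[
X\leq C_K\big(\|\nabla\Bu\|_2+F\big)\|1+\rho\|_3
\leq C_K\big(\|\nabla\Bu\|_2+F\big)\big(1+\bar P(0)+X^{1/2}\big),
\]
and \eqref{Posc} follows from Young's inequality.

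If $\bar P(0)\leq1$, then $\|\rho\|_3\leq C_K$, and \eqref{Necas} with $q=6/5$
gives
\[
\|P-\bar P(0)\|_{6/5}\leq C_K\big(\|\nabla\Bu\|_{3/2}+F\big).
\]
We have $\rho|h(P)-h(z)|\leq2|P-z|$ for all $z\geq0$. For $z\geq P$ this follows
from concavity, and for $z\leq P$ from $\rho\geq z^{1/\gamma}$. Apply
\eqref{LEI} with a cut-off function between $B_4$ and $B_5$, after subtracting
the constant $|\bar\Bu(0)|^2/2+h(\bar P(0))$ from $H$. This yields
\[
\int_{B_4}|\nabla\Bu|^2\leq C\int_{B_5}|\Bu|
\Big(\rho(|\Bu|+K)|\Bv|+|P-\bar P(0)|+|\nabla\Bu|+F(1+\rho)\Big).
\]
H\"older's inequality now gives \eqref{revH}.
\end{proof}

The next lemma transfers integrability from $G$ to $P$.

\begin{lemma}\label{lem:level}
Let $0\leq\varphi\in C^1_0(\Omega)$. For $k,M>0$ and $t>3/2$,
\begin{align}
k\int_{\{\rho>k\}}(P-G)\varphi&=\nu\int(\rho-k)_+\Bu\cdot\nabla\varphi,
\label{lev1}\\
\int_{\{P>M\}}P\varphi&\leq2\int_{\{G>M/2\}}G\varphi
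+2\nu\int_{\{P>M\}}\Big(\frac PM\Big)^{1/2}|\Bu||\nabla\varphi|,\label{lev2}\\
\int P^t\varphi&\leq C(t)\int\big(|G|^t\varphi
+P^{t-1}|\Bu||\nabla\varphi|\big).\label{lev3}
\end{align}
\end{lemma}

\begin{proof}
Since $\rho\in L^2_{loc}$ and $\Bu\in W^{1,2}_{loc}$, the DiPerna-Lions lemma
\cite{DL} gives
\begin{equation}\label{renorm}
\div(b(\rho)\Bu)+\big(\rho b'(\rho)-b(\rho)\big)\div\Bu=0
\end{equation}
for all $b\in C^1$ with bounded derivative. Approximating $(\rho-k)_+$ and using
$\nu\div\Bu=P-G$, we obtain \eqref{lev1}. Take $k^\gamma=M$. On $\{P>M\}$ we
have $\rho/k\leq(P/M)^{1/2}$ and $G\leq P/2+G\mathbf 1_{\{G>M/2\}}$, which
proves \eqref{lev2}. Multiplying \eqref{lev2} by $M^{t-2}$ and integrating over
$M>0$ gives \eqref{lev3}.
\end{proof}

For $B_r(x)\Subset\Omega$ define
\[
\begin{aligned}
Y(x,r)={}&r^a(|\Bu|^2)_{x,r}^{1/2}+r^{1+a}(|\nabla\Bu|^2)_{x,r}^{1/2}
+r^{1+a}(P)_{x,r}\\
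&+\big(r^{1+2a}\|\Bf\|_{L^\infty}+r^{2+a}\|\Bg\|_{L^\infty}\big)^{1/2}.
\end{aligned}
\]
This quantity is continuous in $(x,r)$ and invariant under \eqref{scaling}.
Moreover,
\begin{equation}\label{Ymono}
Y(y,s)\leq(r/s)^2\,Y(x,r)\qquad\text{if }B_s(y)\subset B_r(x).
\end{equation}

\begin{lemma}\label{lem:eps}
There is $\eps_0>0$, depending only on $\gamma_1$ and $\lambda/\mu$, such that
if $Y(x,r)\leq\eps_0$, then all points of $B_{r/2}(x)$ are regular, and
\begin{align}
&Y(y,s)\leq C(s/r)^{1/5}\eps_0
&&\text{for }y\in B_{r/2}(x),\ 0<s\leq r/2,\label{decay}\\
&r^a|\Bu|+r^{1+a}P\leq C&&\text{a.e. in }B_{r/4}(x).\label{Linfty}
\end{align}
\end{lemma}

\begin{proof}
By scaling, take $x=0$ and $r=1$. The proof has three steps.

{\it Step 1. Decay over one scale.} We claim that there are $\theta\in(0,1/64)$
and $\eps_*>0$ such that
\begin{equation}\label{onestep}
Y(0,1)\leq\eps_*\quad\Longrightarrow\quad
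Y(0,\theta)\leq\theta^{a-1/10}\,Y(0,1).
\end{equation}
Fix $\theta\in(0,1/64)$ and suppose that no $\eps_*$ works. Then there are
solutions $(\rho_j,\Bu_j)$, with exponents $\gamma_j\to\gamma$, such that
$\eps_j=Y_j(0,1)\to0$ and $Y_j(0,\theta)>\theta^{a_j-1/10}\eps_j$. Their forces
satisfy $F_j\leq\eps_j^2$. By \eqref{Posc}, the functions $\BU_j=\Bu_j/\eps_j$
and $\Pi_j=P_j/\eps_j$ are bounded by $C$ in $W^{1,2}(B_1)$ and $L^{3/2}(B_1)$,
respectively. Along a subsequence they converge weakly to $\BU$ and $\Pi$, with
$\BU_j\to\BU$ in $L^3(B_1)$, and
\begin{equation}\label{Lame}
\Delta\BU+(\nu-1)\nabla\div\BU=\nabla\Pi .
\end{equation}

Take the divergence of \eqref{Geq}. By the Calder\'on-Zygmund inequality,
$G_j/\eps_j=\Gamma_j+e_j$, where $e_j\to0$ in $L^{3/2}(B_1)$ and $\Gamma_j$ is
harmonic. In particular $|\Gamma_j|\leq M_0/4$ in $B_{1/2}$ for some
$M_0\leq C$. Let $M\geq M_0$. At the points of $B_{1/2}$ where
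$G_j/\eps_j>M/2$, we have $G_j/\eps_j\leq2e_j$. Put
\[
I_i(M)=\limsup_{j\to\infty}\int_{B_{2^{-i}}\cap\{\Pi_j>M\}}\Pi_j\,dx .
\]
Then $I_1(M)\leq CM^{-1/2}$. Inequality \eqref{lev2} at the level $\eps_jM$,
together with $\|\BU_j\|_{L^6}\leq C$, gives
\[
I_{i+1}(M)\leq C\big(I_i(M)/M\big)^{5/6},\qquad i=1,2,3 .
\]
The successive decay exponents are $5/4$, $15/8$ and $115/48$. By weak lower
semicontinuity,
\[
\int_{B_{1/16}}(\Pi-M)_+\,dx\leq CM^{-115/48}\qquad\text{for }M\geq M_0 .
\]
As $115/48>7/3$, it follows that $\|\Pi\|_{L^{10/3}(B_{1/16})}\leq C$. Interior
estimates for the Lam\'e system \eqref{Lame} and the Sobolev embedding then give
$|\BU|\leq C$ in $B_{1/32}$.

Now use \eqref{LEI} with the square of a cut-off function between $B_\theta$ and
$B_{2\theta}$, apply Young's inequality to the viscous flux, and divide by
$\eps_j^2$. The terms containing $\rho_j|\Bu_j|^3$ and the forces tend to zero.
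Therefore
\[
\limsup_{j\to\infty}\int_{B_\theta}|\nabla\BU_j|^2
\leq\frac{C}{\theta^2}\int_{B_{2\theta}}|\BU|^2
+\frac C\theta\int_{B_{2\theta}}\Pi|\BU|\leq C\theta .
\]
Consequently $\limsup_jY_j(0,\theta)/\eps_j\leq C\theta^a$, with $C$ independent
of $\theta$. This is a contradiction if $C\theta^{1/10}<1$, and \eqref{onestep}
follows.

Set $\eps_0=\eps_*/4$. By \eqref{Ymono}, we can iterate \eqref{onestep} around
any $y\in B_{1/2}$, starting from the radius $1/2$. We obtain
\begin{equation}\label{decay2}
Y(y,s)\leq Cs^{a-1/10}\eps_0\qquad\text{for }y\in B_{1/2},\ 0<s\leq1/2,
\end{equation}
which contains \eqref{decay}.

{\it Step 2. Boundedness of $\Bu$ and $G$.} By Poincar\'e's inequality and
\eqref{decay2}, the function $y\mapsto(\Bu)_{y,s}-(\Bu)_{y,s/2}$ has norm at
most $Cs^{-1/10}$ in $L^\infty(B_{1/2})$ and at most $Cs$ in $L^2(B_{1/2})$. Its
norm in $L^{15}(B_{1/2})$ is thus at most $Cs^{7/150}$. Summing over dyadic $s$,
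we get $\|\Bu\|_{L^{15}(B_{1/2})}\leq C$.

In the rest of the proof all spaces are local in $B_{1/2}$, and all bounds are
independent of the solution. Suppose that $P\in L^s$, and let
$1/t=1/(2s)+2/15$. Then $\rho\Bu\otimes\Bu\in L^t$, and the divergence of
\eqref{Geq} gives $G\in L^t$. If $(t-1)/s\leq14/15$, then \eqref{lev3} gives
$P\in L^t$. This argument applies successively along the exponents
\[
\frac32,\qquad\frac{15}{7},\qquad\frac{30}{11},\qquad\frac{60}{19}>3 .
\]
Viewing the momentum equation as a Lam\'e system, we find
$\Bu\in W^{1,60/19}\subset L^\infty$. Once $\Bu$ is bounded, the same argument
works with $t=s+1$. Hence $P$ and $\nabla\Bu$ belong to $L^t$ for every
$t<\infty$. The second form of \eqref{Geq} then shows that $G\in W^{1,t}$, so
$G$ is bounded.

{\it Step 3. Boundedness of $\rho$.} Let $\eta\in C_0^\infty(B_{1/2})$ with
$0\leq\eta\leq1$. In this step the constants may depend on $\eta$. Choose
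$k_0\leq C$ such that $2|G|\leq k_0^\gamma$ on the support of $\eta$. For
$n\geq2$, take $\varphi=\eta^{1+n/\gamma}$ in \eqref{lev1}, multiply by
$k^{n-2}$, and integrate over $k>k_0$. This gives
\[
\frac1n\int\rho^\gamma(\rho^n-k_0^n)_+\,\eta^{1+n/\gamma}
\leq\frac{C(1+n/\gamma)}{n(n-1)}\int\rho^n\eta^{n/\gamma}.
\]
Hence $z=\rho\eta^{1/\gamma}$ satisfies $\int z^n(z^\gamma-C)\leq Ck_0^n$, with
$C$ independent of $n$. Letting $n\to\infty$, we conclude that
$z\leq\max\{k_0,(2C)^{1/\gamma}\}$. This proves the lemma.
\end{proof}

Near a regular point, the Lam\'e system gives $\nabla\Bu\in L^q$ for all
$q<\infty$. It follows that
\begin{equation}\label{Yreg}
Y(x,r)\to0\quad\text{as }r\to0,\quad
\text{locally uniformly in }x\in\Omega\setminus\mS .
\end{equation}
In the other direction, the decay of the Dirichlet integral alone is enough.

\begin{lemma}\label{lem:limit}
If $r^{-\sigma}\int_{B_r(x)}|\nabla\Bu|^2\to0$ as $r\to0$, then $x$ is regular.
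\end{lemma}

\begin{proof}
Let $u_j$ and $p_j$ be the values of $|\bar\Bu(0)|$ and $\bar P(0)$ for the
solution rescaled by \eqref{scaling} with $r=2^{-j}$. Poincar\'e's inequality
gives $u_{j+1}\leq2^{-a}u_j+o(1)$, so $u_j\to0$. Then \eqref{Posc} gives
$p_{j+1}\leq2^{-1-a}p_j+o(1)(1+p_j)$, so $p_j\to0$. The same two inequalities
show that $Y(x,2^{-j})\to0$, and Lemma \ref{lem:eps} applies.
\end{proof}

\section{Regularity below the critical exponent}\label{sec:main}

In this section we prove Theorem \ref{main}. The key estimate is stated in
Subsection \ref{sub:key}, where the theorem is deduced from it. The three
remaining subsections contain its proof.

\subsection{Reduction to a hole-filling inequality}\label{sub:key}
The theorem is local. By \eqref{scaling}, we may assume that
$B_3\Subset\Omega$ and study $\mS\cap B_{1/2}$. For $x\in B_2$, define the
regularity radius
\[
R(x)=\sup\{r\in(0,1]:\ Y(x,r)\leq\eps_0\},\qquad\sup\emptyset=0 .
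\]
The supremum is attained if it is positive, and $R$ is upper semicontinuous. By
Lemma \ref{lem:eps},
\begin{equation}\label{Rdist}
R(x)\leq2\dist(x,\mS).
\end{equation}
Since $\Bu\in L^6$, $\nabla\Bu\in L^2$ and $P\in L^{3/2}$ in $B_3$, Chebyshev's
inequality gives, as $r\to0$,
\begin{equation}\label{volume}
\begin{aligned}
|\{R<r\}|&\leq|\{x\in B_2:\ Y(x,r)>\eps_0\}|\\
&\leq A\big(r^{6a}+r^{2(1+a)}+r^{3(1+a)/2}\big)=o(r^2),
\end{aligned}
\end{equation}
where we used $a>1/3$. By \eqref{Rdist} and \eqref{volume}, the set
$\mS\cap B_1$ can be covered by $o(1/r)$ balls of radius $r$, so it has zero
one-dimensional Hausdorff measure. We can therefore fix a ball $\mB=B_{R_0}$,
$1/2<R_0<1$, whose boundary does not meet $\mS$. Let
\[
E(r)=\int_{\mB\cap\{R<r\}}|\nabla\Bu|^2dx .
\]

\begin{proposition}\label{prop:hole}
There are $L>1$ and $C_*>0$, depending only on $\gamma_1$ and $\lambda/\mu$,
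such that for all sufficiently small $r>0$,
\begin{equation}\label{hole}
E(r)\leq C_*\big(E(Lr)-E(r/L)\big)+Ar .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Since $E(r/L)\leq E(r)$, inequality \eqref{hole} implies
\[
E(s)\leq\frac{C_*}{C_*+1}E(L^2s)+As\qquad\text{for small }s .
\]
Choose $\alpha\in(0,1)$ with $L^{2\alpha}C_*<C_*+1$. It depends only on
$\gamma_1$ and $\lambda/\mu$, and iteration gives
\begin{equation}\label{Edecay}
E(s)\leq As^\alpha\qquad\text{for all }s>0 .
\end{equation}
Let $x\in\mS\cap\mB$. By \eqref{Rdist}, we have $R<2r$ in $B_r(x)$, and hence
$\int_{B_r(x)}|\nabla\Bu|^2\leq Ar^\alpha$ for small $r$. If $\sigma<\alpha$,
this contradicts Lemma \ref{lem:limit}, so there are no singular points. This
proves (i) with
\[
\gamma_0=\max\Big\{\frac52,\ \frac{3-\alpha}{1+\alpha}\Big\},\qquad
\alpha=\alpha\Big(\frac52,\frac\lambda\mu\Big).
\]

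If $\sigma\geq\alpha$, let $0<\beta<\alpha$. By \eqref{Edecay}, the function
$R^{-\beta}|\nabla\Bu|^2$ is integrable over $\mB$. Lemma \ref{lem:limit} shows
that every $x\in\mS\cap\mB$ satisfies
\[
\limsup_{r\to0}r^{-(\sigma-\beta)}\int_{B_r(x)}R^{-\beta}|\nabla\Bu|^2dy>0 .
\]
The set of points where an integrable function has positive upper
$(\sigma-\beta)$-dimensional density is $\mathcal H^{\sigma-\beta}$-null
\cite[Section 2.4.3]{EG}. Letting $\beta\to\alpha$ proves (ii).
\end{proof}

\subsection{Construction of the test function}
We turn to Proposition \ref{prop:hole}. Apply \eqref{scaling} with $x=0$, and
keep the notation $\rho$, $\Bu$, $\mB$, $Y$, $R$, $F$ for the rescaled objects.
The scale $r$ becomes $1$, Dirichlet integrals are multiplied by $r^{2a-1}$, and
$F\leq Ar^{1+2a}$. We have to prove that
\begin{equation}\label{goal}
\int_{\mB\cap\{R<1\}}|\nabla\Bu|^2\leq
C_*\int_{\mB\cap\{1/L\leq R<L\}}|\nabla\Bu|^2+Ar^{2a}.
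\end{equation}

For $x\in\mB$ put
\[
Z=|\bar\Bu|+\bar P,\qquad D(x)=(|\nabla\Bu|^2)_{x,1}^{1/2},\qquad
\bar H=\frac{|\bar\Bu|^2}{2}+h(\bar P).
\]
Clearly $Z+D\leq CY(\cdot,1)$. If $Z,D,F\leq1$, then Poincar\'e's inequality and
\eqref{Posc} give $Y(\cdot,1)\leq C(Z+D+F^{1/2})$. Hence there is a constant
$\delta\in(0,1)$ such that, for small $r$, we have $Y(\cdot,1)\leq\eps_0$ on
\[
\mC=\{x\in\mB:\ Z\leq\delta,\ D\leq\delta\}.
\]
In particular $R\geq1$ on $\mC$, and by \eqref{Linfty},
\begin{equation}\label{calm}
|\Bu|+\rho\leq C\qquad\text{a.e. in }B_{1/4}(x),\quad x\in\mC .
\end{equation}
Choose constants $\tau>0$ and then $\delta'\in(0,\delta/16)$ such that
\begin{equation}\label{levels}
Z\geq\delta/4\ \Longrightarrow\ \bar H\geq4\tau,\qquad\qquad
Z\leq4\delta'\ \Longrightarrow\ \bar H\leq\tau .
\end{equation}
Let $\mD=\{x\in\mB:\ D\geq\delta\}$ and $d=\dist(\cdot,\mD)$, with $d=\infty$ if
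$\mD$ is empty. Define
\[
N=\mC\cap\{d\leq3\},\qquad T=N\cup\big(\mC\cap\{Z\geq\delta'\}\big).
\]
Let $T^*$ be the open $1/4$-neighborhood of $T$, and let $\mO$ be the open
$10$-neighborhood of $\{x\in\mB:\ Z+D\geq\delta'\}$. By \eqref{Yreg} and the
choice of $\mB$, for small $r$ the sets $\mD$ and $T$ are compact and
$T^*\subset\mO\Subset\mB$.

There is a constant $L_0>20$ such that
\begin{equation}\label{Rbounds}
R\geq1/L_0\ \text{ on }T^*,\qquad R<L_0\ \text{ on }\mO .
\end{equation}
The first bound follows from \eqref{decay} applied at the points of $\mC$. For
the second, let $y\in\mO$. There is $z\in B_{10}(y)$ with $Y(z,1)\geq c\delta'$.
If $R(y)>20$, then \eqref{decay} gives $Y(z,1)\leq CR(y)^{-1/5}$, which bounds
$R(y)$.

By \eqref{volume} and \eqref{Rbounds}, the set $\mO$ has measure at most $Ar^2$
in the original variables. In those variables $(\rho\Bf+\Bg)\cdot\Bu\in L^2$, so
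the integral of its modulus over this set is at most $Ar$. After rescaling, we
obtain
\begin{equation}\label{force}
F|\mO|+\int_{\mO}|(\rho\Bf+\Bg)\cdot\Bu|\leq Ar^{2a}.
\end{equation}

All errors below will be measured by
\[
\mE=\int_{T^*}\big(|\nabla\Bu|^2+F\big)dx+|N| .
\]
For $x\in T$, estimate \eqref{Necas} with $q=2$, the bound \eqref{calm} and
Poincar\'e's inequality give
\[
\int_{B_{1/4}(x)}\big(|P-(P)_{x,1/4}|^2+|\Bu-(\Bu)_{x,1/4}|^2\big)
\leq C\int_{B_{1/4}(x)}\big(|\nabla\Bu|^2+F\big).
\]
The values of $\bar P$ and $\bar\Bu$ in $B_{1/8}(x)$ depend only on $P$ and
$\Bu$ in $B_{1/4}(x)$. Summing over a maximal $1/8$-separated subset of $T$, we
get
\begin{equation}\label{osc}
\int_T\big(|P-\bar P|^2+|\Bu-\bar\Bu|^2+|\nabla Z|^2\big)dx\leq C\mE .
\end{equation}

For $s<t$, let $\vartheta_{s,t}$ be the continuous function which equals $0$ on
$(-\infty,s]$, equals $1$ on $[t,\infty]$, and is affine in between. Set
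\[
\psi=\min\big\{\vartheta_{\delta',2\delta'}(Z),\
1-\vartheta_{\delta/2,\delta}(Z),\ \vartheta_{1,2}(d)\big\},
\]
extended by zero outside $\mB$. Then $\{\psi>0\}\subset T$. By \eqref{calm} and
\eqref{osc}, we have $|\nabla\psi|\leq C$ and $\int|\nabla\psi|^2\leq C\mE$. With
$Q=\psi^2P$, equation \eqref{Geq} gives
\[
\nabla\big(Q-\nu\psi^2\div\Bu\big)+\curl(\psi^2\Bo)=\BV\qquad\text{in }\R^3,
\]
where
\[
\BV=\psi^2\big(\rho\Bf+\Bg-\rho\Bu\cdot\nabla\Bu\big)
+2\psi\big(G\nabla\psi+\nabla\psi\times\Bo\big).
\]
Since $\gamma\geq2$, we have $\psi\rho\leq Q^{1/\gamma}$. Using \eqref{calm}
again, we find that on $\{\psi>0\}$
\[
|\BV|\leq CQ^{1/\gamma}\big(|\nabla\Bu|+|\nabla\psi|\big)
+C|\nabla\Bu||\nabla\psi|+CF .
\]
Recall that $|\nabla\psi|\leq C$ and $F\leq1$. For a sufficiently large constant
$C$, the function
\[
\xi=C\big(|\nabla\Bu|+|\nabla\psi|+F^{1/2}\big)\mathbf 1_{\{\psi>0\}}
\]
therefore satisfies
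\[
\nu\psi^2|\div\Bu|+\psi^2|\Bo|\leq\xi,\qquad
|\BV|\leq\xi(Q+\xi)^{1/\gamma},\qquad\int\xi^2\leq C\mE .
\]
Lemma \ref{lem:approx} now provides a Lipschitz function $\tilde h$ and a
function $m\geq0$ with $\int m^2\leq C\mE$ such that, a.e. on $\{\psi=1\}$,
\begin{equation}\label{htilde}
\rho\,|\tilde h-h(P)|\leq Cm,\qquad|\tilde h-h(P)|\leq Cm^{1-1/\gamma},
\end{equation}
while $|\nabla\tilde h|\leq Cm$ a.e. in $\R^3$.

The approximate Bernoulli function is $\tilde H=|\Bu|^2/2+\tilde h$. Our test
function is
\[
\chi=\max\big\{\zeta_+,\ \min\{\zeta_-,\ \vartheta_{2\tau,3\tau}(\tilde H)\}\big\},
\]
where
\[
\zeta_+=\max\big\{\vartheta_{\delta/4,\delta/2}(Z),\ 1-\vartheta_{2,3}(d)\big\},
\qquad\zeta_-=\vartheta_{2\delta',4\delta'}(Z).
\]
It takes values in $[0,1]$, has compact support in $\mO$, and satisfies
\begin{equation}\label{chione}
\chi=1\qquad\text{on }\mD\cup(\mB\setminus\mC)\supset\mB\cap\{R<1\}.
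\end{equation}

\subsection{Estimate of the energy flux}
Let $T_0=\{0<\chi<1\}$. On $T_0$ we have $\zeta_+<1$, so $Z<\delta/2$ and $d>2$.
At a point of $T_0\setminus N$ we have $d>3$. At such a point also $Z>2\delta'$,
because otherwise $\zeta_+=\zeta_-=0$. Thus
\[
T_0\subset T,\qquad\psi=1\ \text{ on }T_0\setminus N .
\]
The gradient of $\chi$ vanishes a.e. outside $T_0$. Inside $T_0$ it is bounded
by $C(|\nabla\Bu|+m+|\nabla Z|+\mathbf 1_N)$. Hence
\begin{equation}\label{gradchi}
\int|\nabla\chi|^2dx\leq C\mE .
\end{equation}

Next we show that the exceptional set
$T_1=T_0\cap\{\chi\neq\vartheta_{2\tau,3\tau}(\tilde H)\}$ is small. Consider a
point of $T_1\setminus N$. There are two cases.

{\it Case 1. $\chi>\vartheta_{2\tau,3\tau}(\tilde H)$.} Then $\tilde H<3\tau$
and $\zeta_+=\chi>0$. As $d>3$, this forces $Z>\delta/4$, so $\bar H\geq4\tau$
by \eqref{levels}.

{\it Case 2. $\chi<\vartheta_{2\tau,3\tau}(\tilde H)$.} Then $\tilde H>2\tau$
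and $\zeta_-<1$. Hence $Z<4\delta'$, so $\bar H\leq\tau$ by \eqref{levels}.

In both cases $|\tilde H-\bar H|\geq\tau$. By \eqref{calm}, \eqref{htilde} and
the H\"older continuity of $h$, this implies
$|\Bu-\bar\Bu|+|P-\bar P|+m\geq c$. Chebyshev's inequality and \eqref{osc} give
\begin{equation}\label{T1}
|T_1|\leq C\mE .
\end{equation}

We can take $\varphi=\chi$ in \eqref{LEI}. Indeed, the gradients of the
mollifications of $\chi$ converge in $L^2$ and are eventually supported in
$T^*$, where the flux is square integrable by \eqref{calm}. Since
$(2+\chi)\nabla\chi$ is the gradient of a compactly supported $W^{1,2}$
function, the continuity equation gives
\[
\int\rho H\Bu\cdot\nabla\chi
=\int\rho\big(H-(2+\chi)\tau\big)\Bu\cdot\nabla\chi .
\]
On $T_0\setminus T_1$ we have $(2+\chi)\tau=\tilde H$, so that
$H-(2+\chi)\tau=h(P)-\tilde h$. It follows from \eqref{calm} and \eqref{htilde}
that
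\[
\rho\,|H-(2+\chi)\tau|\,|\Bu|\leq C\big(m+\mathbf 1_{T_1\cup N}\big)
\qquad\text{a.e. in }T_0 .
\]
Together with \eqref{force}, \eqref{gradchi} and \eqref{T1}, this yields
\begin{equation}\label{flux}
\begin{aligned}
\int\chi|\nabla\Bu|^2
&\leq C\int_{T_0}\big(m+\mathbf 1_{T_1\cup N}+|\nabla\Bu|\big)|\nabla\chi|
+Ar^{2a}\\
&\leq C_1\Big(\int_{T^*}|\nabla\Bu|^2+|N|\Big)+Ar^{2a},
\end{aligned}
\end{equation}
where $C_1$ depends only on $\gamma_1$ and $\lambda/\mu$.

\subsection{The measure of $N$}
It remains to estimate $|N|$. Let $x\in N$. Then $B_6(x)\subset\mO$, and
$B_4(x)$ contains a unit ball centered in $\mD$, so that
\begin{equation}\label{lower}
\int_{B_4(x)}|\nabla\Bu|^2\geq\delta^2 .
\end{equation}
The set $B_6(x)\setminus\mD$ can be covered by a bounded number of unit balls
with centers in this set. Hence
$\int_{B_6(x)\setminus\mD}|\nabla\Bu|^2\leq C_2$. Fix $K\geq1$ such that
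\[
K^2\geq2C_2,\qquad K^2\geq4C_1|B_6| .
\]

{\it Case 1. $\|\nabla\Bu\|_{L^2(B_6(x))}>K$.} Since $\chi=1$ on $\mD$,
\begin{equation}\label{case1}
\int_{B_6(x)}\chi|\nabla\Bu|^2\geq\frac{K^2}{2}.
\end{equation}

{\it Case 2. $\|\nabla\Bu\|_{L^2(B_6(x))}\leq K$.} Since $Z(x)\leq1$, Lemma
\ref{lem:pressure} shows that the norms of $\Bu$ in $W^{1,2}(B_6(x))$ and of $P$
in $L^{3/2}(B_6(x))$ are at most $C_K$. Thus, for $0<s\leq1$,
\[
|B_5(x)\cap\{R<s\}|\leq\frac1{\eps_0}\int_{B_5(x)}Y(y,s)\,dy\leq C_Ks^{1/3}.
\]
By \eqref{lower}, \eqref{revH} and H\"older's inequality,
\[
\delta^2\leq C_K\Big(\|\nabla\Bu\|_{L^2(B_5(x)\cap\{R\geq s\})}
+s^{1/18}+F\Big).
\]
Take $s=1/L$, where the constant $L\geq L_0$ is so large that
$C_Ks^{1/18}\leq\delta^2/4$. For small $r$ we also have $C_KF\leq\delta^2/4$.
Then
\begin{equation}\label{case2}
\int_{B_6(x)\cap\{R\geq1/L\}}|\nabla\Bu|^2\geq c_K .
\end{equation}

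Every $x\in N$ satisfies \eqref{case1} or \eqref{case2}. Integrating over
$x\in N$ and using Fubini's theorem, we obtain
\[
|N|\leq\frac{2|B_6|}{K^2}\int\chi|\nabla\Bu|^2
+\frac{|B_6|}{c_K}\int_{\mO\cap\{R\geq1/L\}}|\nabla\Bu|^2 .
\]
Insert this into \eqref{flux}. By the choice of $K$, the first term is absorbed
by the left-hand side. In view of \eqref{Rbounds} and \eqref{chione}, we arrive
at \eqref{goal}. The constants $K$, $L$ and $C_*$ depend only on $\gamma_1$ and
$\lambda/\mu$, so Proposition \ref{prop:hole} is proved. \qed

\section{Applications of the regularity theorem}\label{sec:appl}

Both applications follow from Theorem \ref{main} once the local energy
inequality has been verified. We begin with an observation used in both proofs.

Suppose that the pressure is a finite sum $\sum_ic_i\rho^{\beta_i}$ with
$c_i>0$ and $\beta_i>1$. Consider a distributional solution with
$\Bu\in W^{1,2}_{loc}$, $\rho\in L^6_{loc}$ and $\rho^{\beta_i}\in L^2_{loc}$.
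All the stresses lie in $L^2_{loc}$, so the momentum equation can be tested with
$\varphi\Bu$. The continuity equation can be tested with $\varphi|\Bu|^2/2$, and
truncation in \eqref{renorm} gives
\[
\div(\rho^{\beta_i}\Bu)+(\beta_i-1)\rho^{\beta_i}\div\Bu=0 .
\]
Combining these identities, we obtain \eqref{LEI} with equality, where now
\begin{equation}\label{genH}
\rho H=\frac{\rho|\Bu|^2}{2}+\sum_i\frac{c_i\beta_i}{\beta_i-1}\rho^{\beta_i}.
\end{equation}

\subsection{Existence of flows with locally bounded density}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We use the standard construction of weak solutions by artificial pressure
\cite[Chapter 4]{NS}; see also \cite{Lions,NN}. For $5/3<\gamma\leq3$, it
provides a fixed finite sum $\pi(\rho)$ of powers $\rho^\beta$ with
$\beta\geq2$, a sequence $\delta\to0$, and solutions $(\rho_\delta,\Bu_\delta)$
of mass $M$ for the pressure
$P_\delta=\rho_\delta^\gamma+\delta\pi(\rho_\delta)$, with the following
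properties.
\begin{enumerate}
\item[(a)] $\rho_\delta\in L^6(\Omega)$ and $P_\delta\in L^2(\Omega)$ for each
$\delta$.
\item[(b)] $\Bu_\delta\rightharpoonup\Bu$ in $W^{1,2}_0(\Omega)$, and
$\rho_\delta$ is bounded in $L^{3(\gamma-1)}(\Omega)$.
\item[(c)] $\rho_\delta\to\rho$ and $\delta\pi(\rho_\delta)\to0$ in
$L^1(\Omega)$, and $(\rho,\Bu)$ solves \eqref{CNS} in the sense of
distributions.
\end{enumerate}
By (a), each $(\rho_\delta,\Bu_\delta)$ satisfies \eqref{LEI} with \eqref{genH}.
Let $q=3(\gamma-1)/\gamma\in(3/2,2]$. By (b), the functions
$\rho_\delta|\Bu_\delta|^2$ are bounded in $L^q(\Omega)$, so $P_\delta$ is
bounded in $L^q_{loc}$ by \eqref{Necas}. Together with (c), this gives
\[
\rho_\delta^\gamma\to P,\quad\delta\pi(\rho_\delta)\to0
\quad\text{in }L^{3/2}_{loc},\qquad\rho_\delta\to\rho\quad\text{in }L^3_{loc}.
\]
Moreover $\Bu_\delta\to\Bu$ in $L^s(\Omega)$ for every $s<6$. Hence the
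right-hand side of the local energy inequality converges, while its left-hand
side is weakly lower semicontinuous. The limit is therefore suitable, and
Theorem \ref{main} applies.
\end{proof}

\subsection{Removable point singularities}

\begin{proof}[Proof of Theorem \ref{thm:remove}]
By \eqref{typeI}, the rescalings \eqref{scaling} about the origin with $r<1/4$
are uniformly bounded in $B_4\setminus B_{1/2}$. Caccioppoli's inequality for
the Lam\'e system gives
\[
\int_{B_{2r}\setminus B_r}|\nabla\Bu|^2dx\leq Ar^\sigma .
\]
As $\sigma>0$ and $1+a<2$, we have $\Bu\in W^{1,2}_{loc}(B_1)$ and
$P\in L^{3/2}_{loc}(B_1)$. Away from the origin, \eqref{LEI} holds by the
observation above. Multiply a test function by a cut-off which vanishes in $B_r$
and equals $1$ outside $B_{2r}$. The resulting errors in the continuity
equation, the momentum equation and \eqref{LEI} are $O(r)$, $O(r^{1-a})$ and
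$O(r^\sigma)$, respectively. Letting $r\to0$, we see that $(\rho,\Bu)$ is a
suitable weak solution in $B_1$. The conclusion follows from Theorem \ref{main}.
\end{proof}

\appendix
\section{An approximation lemma}\label{app}

The enthalpy $h$ is not Lipschitz at vacuum, so an average of the pressure over
a fixed length does not give the bounds needed in Section \ref{sec:main}. In the
following lemma, the length is adapted to the local size of the pressure.

\begin{lemma}\label{lem:approx}
Let $2<\gamma_1\leq\gamma\leq3$. Let $Q\in L^\infty(\R^3)$ and
$\xi\in L^2(\R^3)$ be non-negative and compactly supported. Suppose that
\[
\nabla(Q-q)+\curl\BW=\BV,\qquad|q|+|\BW|\leq\xi,\qquad
|\BV|\leq\xi(Q+\xi)^{1/\gamma}.
\]
Then there are a Lipschitz function $\tilde h$ and a function $m\geq0$ with
$\|m\|_{L^2}\leq C\|\xi\|_{L^2}$ such that
\begin{equation}\label{approx}
|\nabla\tilde h|+(Q+m)^{1/\gamma}|\tilde h-h(Q)|\leq Cm
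\qquad\text{a.e. in }\R^3 .
\end{equation}
The constant $C$ depends only on $\gamma_1$.
\end{lemma}

\begin{proof}
If $\xi=0$, then $Q=0$ and there is nothing to prove. Otherwise let
$\gamma'=\gamma/(\gamma-1)$ and $m=(\mathcal M\xi^{\gamma'})^{1/\gamma'}>0$,
where $\mathcal M$ is the Hardy-Littlewood maximal operator. Since
$\gamma'\leq\gamma_1/(\gamma_1-1)<2$, we have $\|m\|_{L^2}\leq C\|\xi\|_{L^2}$.

Let $\phi_s(y)=e^{-|y|/s}/(8\pi s^3)$, and write $v_s=\phi_s*v$. Fix a smooth
non-decreasing function $\vartheta$ which equals $0$ on $[0,1]$ and $1$ on
$[2,\infty)$. By homogeneity, there is $c_\gamma\leq C$ such that
\[
h(z)=c_\gamma\int_0^\infty\vartheta(s^\gamma z)\,s^{-\gamma}ds
\qquad\text{for }z\geq0 .
\]
We define
\[
\tilde h(x)=c_\gamma\int_0^\infty
\vartheta\big(s^\gamma Q_s(x)\big)\,s^{-\gamma}ds .
\]
The integrand vanishes for small $s$ because $Q$ is bounded, and
$|\nabla Q_s|\leq Q_s/s$. Hence $\tilde h$ is Lipschitz.

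{\it Step 1. Dependence of $Q_s$ on $x$ and $s$.} Convolution with a kernel that
has an integrable, radially decreasing majorant is controlled by $\mathcal M$
\cite[Section III.2]{Stein}. Thus $|q_s|\leq\xi_s\leq m$ and
$|\nabla q_s|+|\nabla\BW_s|\leq Cm/s$. By H\"older's inequality with respect to
the measure $\phi_s\,dy$,
\begin{equation}\label{Vconv}
\int\Big(1+\frac{|y|}{s}\Big)\phi_s(y)|\BV(x-y)|\,dy
\leq Cm(x)\big(Q_s(x)+m(x)\big)^{1/\gamma}.
\end{equation}
Convolving the equation with $\phi_s$, we obtain
\begin{equation}\label{gradQ}
|\nabla Q_s|\leq Cm\big(s^{-1}+(Q_s+m)^{1/\gamma}\big).
\end{equation}
Next, $\partial_s\phi_s=-\div(y\phi_s/s)$, and the radial field $y\phi_s/s$ is
curl free. Therefore
\begin{equation}\label{dsQ}
\partial_s(Q-q)_s(x)=-\int\phi_s(y)\,\frac ys\cdot\BV(x-y)\,dy .
\end{equation}

Fix a Lebesgue point $x$ of $Q$ and $q$ at which $|q|\leq m<\infty$. From now on
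all functions are evaluated at $x$. Put $X(s)=Q_s-q_s+2m$ for $s\geq0$, where
$Q_0=Q$ and $q_0=q$. Then $X$ is continuous and
\begin{equation}\label{XQ}
Q_s+m\leq X(s)\leq Q_s+3m .
\end{equation}
By \eqref{Vconv} and \eqref{dsQ}, we have $|X'|\leq CmX^{1/\gamma}$. Set
$\ell=X(0)^{-1/\gamma}$ and $\eta=m/X(0)\in(0,1]$. Integration gives, for some
constant $C_0\geq1$,
\[
\Big|\Big(\frac{X(s)}{X(0)}\Big)^{1/\gamma'}-1\Big|\leq C_0\eta\,\frac s\ell .
\]
Consequently, for $0\leq s\leq s_*:=\ell/(2C_0\eta)$,
\begin{equation}\label{Xcomp}
\frac14\leq\frac{X(s)}{X(0)}\leq\frac94,\qquad
|Q_s-Q|\leq Cm\Big(1+\frac s\ell\Big).
\end{equation}

{\it Step 2. The gradient of $\tilde h$.} With
$J=\{s:\ 1\leq s^\gamma Q_s\leq2\}$, we have
\[
|\nabla\tilde h|\leq C\int_J|\nabla Q_s|\,ds .
\]
Let $s_1=m^{-1/\gamma}/(2C_0)$. Since $m^{-1/\gamma}=\ell\eta^{-1/\gamma}$, we
have $s_1\leq s_*$. On $J$ we have $|\nabla Q_s|\leq2s^{-\gamma-1}$, so the part
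$s\geq s_1$ contributes at most $Cm$. If $s\in J$ and $s\leq s_1$, then
$Q_s\geq s^{-\gamma}\geq m$. In this case \eqref{XQ} and \eqref{Xcomp} show that
$c\ell\leq s\leq C\ell$, and \eqref{gradQ} gives $|\nabla Q_s|\leq Cm/s$. This
part also contributes at most $Cm$.

{\it Step 3. The error.} We have
\[
|\tilde h-h(Q)|\leq C\int_0^\infty
\big|\vartheta(s^\gamma Q_s)-\vartheta(s^\gamma Q)\big|\,s^{-\gamma}ds .
\]
For $s\leq\min\{12\ell,s_*\}$, the integrand is at most $C|Q_s-Q|\leq Cm$, so
this range contributes at most $Cm\ell$. If $12\ell\leq s\leq s_*$, then
$\eta\leq1/24$. By \eqref{XQ} and \eqref{Xcomp}, both $Q_s$ and $Q$ are then at
least $X(0)/8$. Since $s^\gamma X(0)/8\geq2$, the integrand vanishes. Finally,
the range $s\geq s_*$ contributes at most
\[
Cs_*^{1-\gamma}\leq C\eta^{\gamma-1}\ell^{1-\gamma}
\leq C\eta\,\ell^{1-\gamma}=Cm\ell,
\]
because $\gamma\geq2$. As $\ell\leq(Q+m)^{-1/\gamma}$, estimate \eqref{approx}
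follows.
\end{proof}

\end{document}
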